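\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=28truemm]{geometry}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[dfn]{Assumption}
\numberwithin{equation}{section}

\newcommand{\X}{\mathscr{X}}
\newcommand{\Y}{\mathscr{Y}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\GS}{\operatorname{GS}}
\newcommand{\WP}{\mathrm{WP}}

\title[Analytic torsion and real mirror symmetry]{Analytic torsion for Calabi--Yau threefolds with a vector bundle and real mirror symmetry in genus one}
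\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a holomorphic torsion invariant of a Calabi--Yau threefold with an action of a group of odd order and an equivariant vector bundle satisfying a tadpole condition. We determine its curvature and its singularity at a conifold point. On the mirror quintic with the Hori--Walcher bundle we compute the invariant up to a constant, and we prove that it gives the generating function of the annulus and Klein bottle invariants of the real quintic. This is the real analogue of the theorem of Fang--Lu--Yoshikawa on genus one mirror symmetry.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Analytic torsion depends on a K\"ahler metric, but suitable products of torsions and correction terms do not. The main problem about such an invariant is to identify it, either with an automorphic form or with a generating function of curve counts. In this paper we construct a new invariant of this kind and identify it with the genus one potential of the real quintic threefold.

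In \cite{BCOV}, Bershadsky--Cecotti--Ooguri--Vafa predicted that genus one Gromov--Witten invariants are computed by analytic torsion on the mirror. In \cite{FLY}, Fang--Lu--Yoshikawa constructed the required invariant and calculated it for the mirror quintic. Eriksson--Freixas i Montplet--Mourougane extended this to all dimensions (\cite{EFM1}, \cite{EFM2}). In \cite{Y1}, Yoshikawa used equivariant torsion to construct an invariant of K3 surfaces with involution. In \cite{I1}, \cite{I2}, Imaike did so for manifolds of $K3^{[2]}$-type, and identified the invariant in certain cases from its curvature and its singularities. We follow the same plan.

Mirror symmetry also has a real version. In genus zero, the disk invariants of the real quintic \cite{PSW} correspond to a normal function on the mirror quintic (Morrison--Walcher \cite{MW}). In genus one, Walcher predicted the annulus and Klein bottle invariants (\cite{W1}, \cite{W2}), and Popa--Zinger \cite{PZ} proved his formulas on the enumerative side. On the mirror side these formulas were found by solving holomorphic anomaly equations and fitting the ambiguity to the enumerative data. They have been expected to come from analytic torsion (\cite{BCOV}, \cite{W1}), but to our knowledge no such torsion invariant has been constructed.

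The difficulty is that the anomaly of the torsion of a vector bundle is not divisible by $c_1(X)$, so the correction terms of \cite{FLY} and \cite{I1} cannot remove it. We use the Green--Schwarz mechanism, which Costello--Li \cite{CL} established for the perturbative type I topological string with gauge algebra $\mathfrak{so}(8)$. For a heterotic discussion in terms of torsion, see \cite{A}. We take a combination of torsions whose anomaly is the square of an exact form, and we correct it by an archimedean height pairing.

\medskip

Let $X$ be a Calabi--Yau threefold with an action of a group $G$ of odd order preserving the holomorphic $3$-form, and let $E$ be an equivariant holomorphic vector bundle. We call $(X,G,E)$ \emph{admissible} if $H^*(X,\wedge^2E)^G=0$ and if $\Sym^2E-\wedge^2E$ and $\bigoplus_p\Omega^p_X$ have the same equivariant Chern character. The second condition is the \emph{tadpole condition}. For trivial $G$, it says that $E$ has rank $8$ and that $c_1(E)=c_3(E)=0$ and $2c_2(E)=c_2(X)$ rationally. Writing $\tau^G$ for the torsion of $G$-invariant forms, we set
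$$
\tau(X,G,E)=\tau^G(\wedge^2E)^2\,\tau^G(\OO_X)\,\tau^G(\Omega^1_X)\,
\frac{\vol(X)}{\vol_{L^2}(H^2(X,\mathbb{Z})^G)}\,e^{\GS}.
$$
The Green--Schwarz term $\GS$ is given in Definition \ref{d-1-4}.

\begin{thm}[Theorem \ref{t-1-5}]\label{t-0-1}
The number $\tau(X,G,E)$ is independent of the invariant K\"ahler metric on $X$ and of the invariant hermitian metric on $E$. In a family of admissible triples,
$$
-dd^c\log\tau=c_1(H^{2,1},h_{L^2})-c_1(H^{3,0},h_{L^2})-\omega_E .
$$
Here $H^{p,q}$ are the $G$-invariant Hodge bundles, and $\omega_E$ is the form \eqref{e-1-3}, which is quadratic in the infinitesimal invariants of the normal functions attached to $E$.
\end{thm}

This has the shape of Walcher's one-loop anomaly equation. The next result shows that the exponent at a conifold point is universal.

\begin{thm}[Theorem \ref{t-2-4}]\label{t-0-2}
For a nodal degeneration satisfying Assumption \ref{a-2-1},
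$$
\log\tau(s)=\tfrac14\log|s|^2+O(\log\log|s|^{-1})\qquad(s\to0).
$$
\end{thm}

\medskip

We now state the main result. Put $\vartheta_z=z\,d/dz$ and
$$
\mathcal{L}=\vartheta_z^4-5z\prod_{k=1}^4(5\vartheta_z+k),\qquad I_0=\sum_{d\geq0}\frac{(5d)!}{(d!)^5}z^d .
$$
The mirror coordinate $q=z+770z^2+\cdots$ is defined by $\mathcal{L}(I_0\log q)=0$. Put $\vartheta_q=q\,d/dq$ and
$$
I_1=\vartheta_z\log q,\qquad Y=\frac{5}{(1-5^5z)I_0^2I_1^3},\qquad
\mathcal{T}=\frac2{I_0}\sum_{d>0\text{ odd}}\frac{(5d)!!}{(d!!)^5}z^{d/2}.
$$
By \cite{PSW}, $\mathcal{T}$ is the disk potential of the real quintic. Let $A_{2d}$ and $\widetilde K_{2d}$ be its annulus and one-point Klein bottle invariants, defined by the localization sums of \cite{W2} and \cite{PZ}. Set $\mathcal{A}=\sum_{d\geq1}A_{2d}q^d$ and $\mathcal{K}=\sum_{d\geq1}\widetilde K_{2d}q^d/(2d)$. By \cite[Theorems 3 and 4]{PZ},
\begin{equation}\label{e-0-1}
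\vartheta_q\mathcal{A}=-\frac{(\vartheta_q^2\mathcal{T})^2}{2Y},\qquad
\mathcal{K}=-\frac12\log\bigl((1-5^5z)^{1/4}I_1\bigr).
\end{equation}
These two formulas are all that we use from the enumerative side. We do not address the comparison of the localization sums with the intrinsic real invariants of \cite{GZ}.

On the mirror side, let $X_w\subset\PP^4$ be the quintic $\sum x_i^5=w^2\prod x_i$, with the usual action of $G\cong(\mathbb{Z}/5)^3$, and put $z=w^{-10}$. The matrix factorization of Hori--Walcher (\cite{HW}, \cite{MW}), which is the proposed mirror of the real locus, defines an orthogonal bundle $E_w$ of rank $8$ on $X_w$.

\begin{thm}[Theorem \ref{t-4-3}, Corollary \ref{c-4-4}]\label{t-0-3}
The triple $(X_w,G,E_w)$ is admissible if $w\neq0$ and $w^{10}\neq5^5$. There is a constant $C>0$ such that, near $z=0$,
$$
\tau(X_w,G,E_w)=C\,\bigl|\exp\bigl(-\mathcal{A}(q)-\mathcal{K}(q)\bigr)\bigr|^4\,
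\Bigl\|q\frac{d}{dq}\Bigr\|_{\WP}^2\,e^{4\pi\im(\nu,r)}.
$$
Here $\|\cdot\|_{\WP}$ is the Weil--Petersson metric, and $r$ and $\nu$ are the real lift and the canonical holomorphic lift \eqref{e-4-3} of the normal function of $E_w$. With $t=\log q$, the holomorphic limit of $-\frac12\partial_t\log\tau$ as $\bar t\to-\infty$ equals $\partial_t(\mathcal{A}+\mathcal{K})$.
\end{thm}

The last two factors in the formula are determined by genus zero data. They play the role of the Petersson factor and the Gaussian factor in the norm of a theta function. The definition of $\tau$ has no adjustable parameter, so both holomorphic ambiguities in Walcher's formulas are derived here from the geometry of the mirror. Theorem \ref{t-4-2} gives a formula for $\tau$ on the whole moduli space.

\medskip

The paper has four sections. In Section 1, we construct $\tau$ and compute its curvature. In Section 2, we study its singularities. In Section 3, we show that the Hori--Walcher bundle is admissible and determine its normal function. In Section 4, we prove Theorem \ref{t-0-3}.

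\section{Construction of the invariant}

A Calabi--Yau threefold is a connected smooth projective threefold $X$ with trivial canonical bundle and $h^{1,0}=h^{2,0}=0$. Throughout, $G$ is a finite group of odd order acting faithfully on $X$ and trivially on $H^0(X,K_X)$. All bundles are equivariant and all metrics are invariant. We set $d^c=(\partial-\bar\partial)/4\pi i$ and $\Theta=\bigoplus_p\Omega^p_X$. On $H^3(X,\C)^G$ we use the symplectic form
$$
(a,b)=\frac1{|G|}\int_Xa\wedge b .
$$

\subsection{Equivariant analytic torsion}

Fix a K\"ahler metric on $X$ and a hermitian holomorphic bundle $F$. Let $\zeta_j$ be the spectral zeta function of $(\bar\partial+\bar\partial^*)^2$ on $A^{0,j}(X,F)^G$. We set
$$
\tau^G(F)=\exp\Bigl(-\sum_j(-1)^jj\,\zeta_j'(0)\Bigr),\qquad
\lambda^G(F)=\bigotimes_j\bigl(\det H^j(X,F)^G\bigr)^{(-1)^j}.
$$
Thus $\log\tau^G$ is the average over $G$ of the logarithms of the equivariant torsions. The Quillen metric on $\lambda^G(F)$ is $\|\cdot\|_Q^2=\tau^G(F)\|\cdot\|^2_{L^2}$. Since $\dim X$ is odd, the Hodge star operator gives $\tau^G(\Omega^{3-p}_X)=\tau^G(\Omega_X^p)$.

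Let $f:\X\to S$ be a smooth projective family with a fiberwise action of $G$ and a fiberwise K\"ahler metric. Then the Quillen metric on $\lambda^G(F)$ is smooth, even where the cohomology jumps, and
\begin{equation}\label{e-1-1}
c_1(\lambda^G(F),\|\cdot\|_Q)=\frac1{|G|}\sum_{g\in G}\bigl[f_*(\Td_g\ch_g(F))\bigr]^{(1,1)}.
\end{equation}
Here $\Td_g$ is the equivariant Todd form of $T\X/S$, and $f_*$ is integration along the fibers of $\X^g\to S$. See \cite{BGS}, \cite{Bi}, \cite{Ma} and \cite[Section 1]{Y3}. We also use the anomaly formula of \cite{Bi}. It expresses the change of $\log\|\cdot\|_Q^2$, under a change of the metric on $F$ or along a short exact sequence, as the average of the integrals over $X^g$ of $\Td_g$ times the Bott--Chern form of $\ch_g$.

\subsection{A pairing of exact forms}

Let $Z$ be a compact K\"ahler manifold, and let $\alpha,\alpha'\in\bigoplus_pA^{p,p}(Z)$ be $d$-exact. Write $\alpha=dd^c\beta$ with $\beta\in\bigoplus_pA^{p,p}(Z)$, and set
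$$
\langle\alpha,\alpha'\rangle=\int_Z\beta\wedge\alpha' .
$$
By Stokes' theorem this is well defined and symmetric. If $\alpha=d\gamma$, then the class $[\gamma-d^c\beta]$ is independent of $\beta$ by the $dd^c$-lemma.

\begin{lem}\label{l-1-1}
Let $\alpha=d\gamma$ and $\alpha'=d\gamma'$. For any K\"ahler metric, $|\langle\alpha,\alpha'\rangle|\leq4\pi\|\gamma\|_{L^2}\|\gamma'\|_{L^2}$, and the harmonic representative of $[\gamma-d^c\beta]$ has norm at most $\|\gamma\|_{L^2}$.
\end{lem}

\begin{proof}
We may take $\beta$ in the image of $d^*(d^c)^*$. Since $d^c$ and $d^*$ anticommute, $d^c\beta$ is coexact, so it is the coexact part of $\gamma$. This gives the second assertion, and also $\|d\beta\|=4\pi\|d^c\beta\|\leq4\pi\|\gamma\|$. The first follows from $\langle\alpha,\alpha'\rangle=-\int d\beta\wedge\gamma'$.
\end{proof}

Let $f:\Y\to S$ be a smooth projective family over a ball. Let $\alpha\in\bigoplus_pA^{p,p}(\Y)$ be closed and exact on the fibers. Then $\alpha=d\gamma$ on $\Y$. Using the Green operators of the fibers, choose $\beta\in\bigoplus_pA^{p,p}(\Y)$ with $\alpha=dd^c\beta$ on every fiber. We call
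$$
r(s)=[(\gamma-d^c\beta)|_{\Y_s}]\in H^{\mathrm{odd}}(\Y_s,\C)
$$
a \emph{lift of the normal function} of $\alpha$. It is unique up to a flat section, and it can be taken real if $\alpha$ is real. It does not change if we add to $\alpha$ the $dd^c$ of a form in $\bigoplus_pA^{p,p}(\Y)$. We write $d=\partial+\bar\partial$ for the Gauss--Manin connection. The next lemma is a version for smooth forms of Hain's curvature formula for the archimedean height \cite{Ha}.

\begin{lem}\label{l-1-2}
The form $\partial r$ takes values in $\bigoplus_pH^{p-1,p}$, and $\bar\partial r$ takes values in $\bigoplus_pH^{p,p-1}$. If $(\alpha',r')$ is another such pair and $s^a$ are real coordinates on $S$, then
$$
dd^c\langle\alpha,\alpha'\rangle=[f_*(\alpha\wedge\alpha')]^{(1,1)}+\sum_{a,b}\Bigl(\int_{\Y_s}\partial_ar\wedge\partial_br'\Bigr)ds^a\wedge ds^b .
$$
\end{lem}

\begin{proof}
The form $\alpha_0=\alpha-dd^c\beta=d(\gamma-d^c\beta)$ vanishes on the fibers. By Cartan's formula, the derivative of $r$ along a vector field is the class of the contraction of $\alpha_0$ with a lift of this vector field. Lifts of type $(1,0)$ and $(0,1)$ give the first assertion.

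In a smooth trivialization, $\alpha_0=\sum ds^a\wedge\phi_a$ modulo terms of degree at least two in $ds$, and $[\phi_a]=\partial_ar$. Since $\phi_a$ is odd, the part of degree two of $f_*(\alpha_0\wedge\alpha_0')$ is minus the sum in the statement. On the other hand,
$$
\alpha\wedge\alpha'-\alpha_0\wedge\alpha_0'=dd^c(\beta\wedge\alpha'+\alpha_0\wedge\beta'),
$$
and the integral of $\beta\wedge\alpha'+\alpha_0\wedge\beta'$ over a fiber is $\langle\alpha,\alpha'\rangle$.
\end{proof}

\subsection{The invariant and its curvature}

Let $\Psi$ be the operator that multiplies $(p,p)$-forms by $2^p$. Since $|G|$ is odd, $g\mapsto g^2$ is a bijection and $X^g=X^{g^2}$. For a hermitian bundle $E$, we define forms $W_g$ and $\rho_g$ on $X^g$ by
$$
\Psi W_{g^2}=\ch_g(\Theta),\qquad\rho_g=\ch_g(E)-W_g .
$$
In a family, the same formulas define closed forms on $\X^g$. Since $\ch_g(\Sym^2E)-\ch_g(\wedge^2E)=\Psi\ch_{g^2}(E)$, the tadpole condition says that every $\rho_g$ is exact on $X^g$.

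\begin{lem}\label{l-1-3}
In any family,
$$
\sum_g\bigl[f_*\bigl(\Td_g\,(4\ch_g(\wedge^2E)+\ch_g(\Theta))\bigr)\bigr]^{(1,1)}
=2\sum_g\bigl[f_*(\Td_g\,\rho_g^2)\bigr]^{(1,1)}.
$$
\end{lem}

\begin{proof}
Consider a component of $\X^g$ of relative dimension $n$. For a tangent Chern root $x$, and for a normal root $y$ with eigenvalue $\zeta$, we have
$$
\frac{2x\,(1+e^{-x})}{1-e^{-2x}}=\frac{2x}{1-e^{-x}},\qquad
\frac{1+\zeta^{-1}e^{-y}}{1-\zeta^{-2}e^{-2y}}=\frac1{1-\zeta^{-1}e^{-y}}.
$$
Hence $\Psi(\Td_{g^2}W_{g^2})=2^n\Td_g$, as in the Adams--Riemann--Roch theorem. So, for any sum $\phi$ of $(p,p)$-forms,
\begin{equation}\label{e-1-2}
[\Td_g\,\Psi\phi]^{(n+1,n+1)}=2\,[\Td_{g^2}W_{g^2}\,\phi]^{(n+1,n+1)}.
\end{equation}
Now $4\ch_g(\wedge^2E)+\ch_g(\Theta)=2\ch_g(E)^2+\Psi(W_{g^2}-2\ch_{g^2}(E))$. We apply \eqref{e-1-2} and sum over $g$.
\end{proof}

Let $\vol_{L^2}(H^2(X,\mathbb{Z})^G)$ be the Gram determinant, for the $L^2$-metric, of a basis of $H^2(X,\mathbb{Z})^G$ modulo torsion.

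\begin{dfn}\label{d-1-4}
For an admissible triple $(X,G,E)$, we set
\begin{gather*}
\GS=\frac1{|G|}\sum_{g\in G}\langle\rho_g,\Td_g\rho_g\rangle_{X^g},\\
\tau(X,G,E)=\tau^G(\wedge^2E)^2\,\tau^G(\OO_X)\,\tau^G(\Omega^1_X)\,
\frac{\vol(X)}{\vol_{L^2}(H^2(X,\mathbb{Z})^G)}\,e^{\GS}.
\end{gather*}
\end{dfn}

The number $\GS$ is real, because complex conjugation exchanges the terms of $g$ and $g^{-1}$. In a family, let $r_g$ be a local lift of the normal function of $\rho_g$. We set
\begin{equation}\label{e-1-3}
\omega_E=\frac1{|G|}\sum_g\sum_{a,b}\Bigl(\int_{X^g}\Td_g\wedge\,\partial_ar_g\wedge\partial_br_g\Bigr)ds^a\wedge ds^b .
\end{equation}
A change of metrics alters $\rho_g$ by the $dd^c$ of a Bott--Chern form, so $dr_g$ and $\omega_E$ are independent of the metrics. We write $r=r_1$, and we always take it in $H^3(X,\mathbb{R})^G$. The term $g=1$ of $\omega_E$ is then $d(r,dr)$.

\begin{thm}\label{t-1-5}
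The number $\tau(X,G,E)$ is independent of the metrics. In a smooth projective family of admissible triples, it is smooth and
$$
-dd^c\log\tau=c_1(H^{2,1},h_{L^2})-c_1(H^{3,0},h_{L^2})-\omega_E .
$$
\end{thm}

\begin{proof}
The product of torsions in Definition \ref{d-1-4} is the square root of $\tau^G(\wedge^2E)^4\tau^G(\Theta)$. The bundle $\wedge^2E$ has no invariant cohomology, and Serre duality gives
$$
\tfrac12c_1(\lambda^G(\Theta),h_{L^2})=c_1(H^{3,0},h_{L^2})-c_1(H^{2,1},h_{L^2})
-dd^c\log\frac{\vol(X)}{\vol_{L^2}(H^2(X,\mathbb{Z})^G)}.
$$
By Lemma \ref{l-1-2}, $dd^c\GS=|G|^{-1}\sum_g[f_*(\Td_g\rho_g^2)]^{(1,1)}+\omega_E$. Together with \eqref{e-1-1} and Lemma \ref{l-1-3}, this proves the curvature formula for any smooth family of metrics.

Given two choices of metrics on $(X,E)$, interpolate between them on the constant family over $\PP^1$. Then $\omega_E=0$. Since $H^3(X)$ is primitive, its $L^2$-metric does not depend on the K\"ahler metric. Hence $\log\tau$ is harmonic on $\PP^1$, and so it is constant.
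\end{proof}

\section{The singularity of the invariant}

Let $\X$ be a smooth projective fourfold with an action of $G$, and let $\E$ be a vector bundle on $\X$. Let $f$ be an invariant morphism from $\X$ to a smooth projective curve whose general fiber is an admissible triple. Fix a coordinate disk $(\varDelta,s)$ on the curve such that the fibers over $\varDelta\setminus\{0\}$ are smooth and admissible. We identify $f$ with $s\circ f$. A function has \emph{polylogarithmic growth} if it is $O(|\log|s||^k)$ on sectors for some $k$.

We use a K\"ahler metric on $\X$ and a hermitian metric on $\E$. The two volumes in Definition \ref{d-1-4} are determined by intersection numbers with the K\"ahler class, so they are constant in $s$. The precise results of this section concern the following case.

\begin{assumption}\label{a-2-1}
The singular points of $X_0$ are ordinary double points and form one free $G$-orbit. The monodromy acts nontrivially on $H^3(X_s,\C)^G$. The sheaves $(R^jf_*\wedge^2\E)^G$ vanish near $0$.
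\end{assumption}

Let $\mu:\widetilde\X\to\X$ be a smooth equivariant projective modification over $0$ such that the fiber over $0$ has simple normal crossing support and the coefficients of $df$ generate an invertible ideal $\OO(-D)$. Over $\varDelta$ we obtain an exact sequence of bundles with smooth induced metrics
\begin{equation}\label{e-2-1}
0\to U\to\mu^*T\X\to N\to0,
\end{equation}
where $U$ extends the relative tangent bundle. The smooth form $\ell=c_1(N)$ equals $dd^c\log\|df\|^2$ outside $D$. Under Assumption \ref{a-2-1}, we take $\mu$ to be the blowup of the nodes. Then $D$ consists of $|G|$ copies of $\PP^3$. On each of them $\ell$ is the hyperplane class $x$, and $\Td(U)=(1-e^{-x})/x$.

\subsection{The singularity of analytic torsion}

We use two results of Yoshikawa. First, let $\xi$ be a hermitian bundle on $\X$, and let $\sigma$ generate $\lambda^G(\xi)$ at $0$. By \cite[Theorem 3.1]{Y3}, which extends \cite{Y2} and the appendix of \cite{I2},
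\begin{equation}\label{e-2-2}
\log\|\sigma\|_Q^2=\frac1{|G|}\sum_g\alpha_g(\xi)\log|s|^2+O(1).
\end{equation}
Here the constant $\alpha_g(\xi)$ vanishes if $g$ fixes no critical point of $f$ on $X_0$, and
$$
\alpha_1(\xi)=\int_D\frac{1-\Td(N)^{-1}}{c_1(N)}\,\mu^*\bigl(\Td(T\X)\ch(\xi)\bigr).
$$
Second, for a smooth closed $(3,3)$-form $\phi$ on $\widetilde\X$, we have by \cite[Corollary 4.6]{Y2}
\begin{equation}\label{e-2-3}
\int_{X_s}\log\|df\|^2\,\phi=\Bigl(\int_D\phi\Bigr)\log|s|^2+O(1).
\end{equation}
Note also that integrals of smooth forms over $X_s^g$ are bounded, and that $\log\|df\|=O(\log|s|)$ on $X_s$ by the \L ojasiewicz inequality. The next proof follows \cite[Section 5]{FLY} and \cite[Section 1]{I2}.

\begin{prop}\label{p-2-2}
The logarithms of $\tau^G(\wedge^2E_s)$, $\tau^G(\OO_{X_s})$ and $\tau^G(\Omega^1_{X_s})$ are $O(\log|s|)$. Under Assumption \ref{a-2-1}, they have the form $a\log|s|^2+O(\log\log|s|^{-1})$ with $a=-\frac{28}{120}$, $-\frac1{120}$ and $\frac{27}{120}$, respectively.
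\end{prop}

\begin{proof}
The torsion $\tau^G(\wedge^2E_s)$ is the squared Quillen norm of the canonical section of $\lambda^G(\wedge^2\E)$. This section is meromorphic, and it is a generator under Assumption \ref{a-2-1}. In that case each component of $D$ contributes $-\operatorname{rk}(\xi)/120$ to $\alpha_1(\xi)$. So \eqref{e-2-2} settles the case of $\wedge^2E_s$, which has rank $28$. It also gives the coefficient $-1/120$ for the Quillen metric on $\lambda^G(\OO_\X)$.

By means of $df:\OO_\X\to\Omega^1_\X$, we extend $\lambda^G(\Omega^1_{X_s})$ to $\varDelta$ as $\lambda^G(\Omega^1_\X)\otimes\lambda^G(\OO_\X)^{-1}$. The Bott--Chern forms of \eqref{e-2-1} are smooth, so they give a bounded term in the anomaly formula. The metric induced on $\OO_\X$ by $df$ is $\|df\|^2$. Replacing the constant metric by it changes $\log\|\cdot\|_Q^2$ on $\lambda^G(\OO_\X)$ by
$$
\frac1{|G|}\sum_g\int_{X^g_s}\log\|df\|^2\,\Td_g(U)\,\frac{1-e^{-\ell}}{\ell}=O(\log|s|).
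$$
Under Assumption \ref{a-2-1}, the terms with $g\neq1$ are bounded. By \eqref{e-2-3}, the coefficient of $\log|s|^2$ in this expression is then the coefficient of $x^3$ in $((1-e^{-x})/x)^2$, namely $-30/120$. Hence the Quillen metric on our extension has coefficient $(-4+1+30)/120=27/120$.

It remains to treat the $L^2$-metrics. For a generator of $\lambda^G(\Omega^p_{\widetilde\X/\varDelta}(\log))$, the logarithm of the $L^2$-norm is $O(\log|s|)$, and it is $O(\log\log|s|^{-1})$ if the monodromy is unipotent (\cite{Sc}, \cite{St}, \cite[Theorem 4.4]{EFM1}). Our extensions differ from these by a power of $s$, which proves the first assertion.

Under Assumption \ref{a-2-1} the monodromy is unipotent, so it suffices to show that the extensions agree. This is clear for $p=0$. For $p=1$, we have $\mu_*\Omega^1_{\widetilde\X}=\Omega^1_\X$, the sheaf $R^1\mu_*\Omega^1_{\widetilde\X}$ has length one at each node, and the higher direct images vanish. Let $\widetilde X_0$ be the strict transform of $X_0$, and let $\chi^G$ be the Euler characteristic of invariant cohomology. By the residue sequence, the exponent of $s$ relating the two extensions is, up to sign,
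$$
\chi^G(\OO_{\widetilde X_0})+\chi^G(\OO_D)-1-\chi^G(\OO_{X_s}).
$$
The last term comes from replacing $df$ by $df/f$. We have $\chi^G(\OO_D)=1$, and $\chi^G(\OO_{\widetilde X_0})=\chi^G(\OO_{X_s})$ because nodes are rational singularities. So the exponent is zero.
\end{proof}

\subsection{The singularity of the Green--Schwarz term}

\begin{prop}\label{p-2-3}
The function $\GS$ and the Hodge norm of $r$ have polylogarithmic growth. Under Assumption \ref{a-2-1}, we have $\GS=\frac12\log|s|^2+O(1)$, and $r$ can be chosen single valued on $\varDelta\setminus\{0\}$ with bounded Hodge norm.
\end{prop}

\begin{proof}
The forms $\rho_g$ and $\Td_g$ extend smoothly to the horizontal part of $\widetilde\X^g$. Let $\Y$ be a semistable reduction of this family over a disk. The class of $\rho_g$ on $\Y$ vanishes on the general fiber. By the Clemens--Schmid sequence \cite{Cl} it is supported on the central fiber $\Y_0$, so it vanishes on $\Y\setminus\Y_0$. Therefore $\rho_g=d\gamma$, where $\gamma$ is a smooth form with logarithmic poles along $\Y_0$.

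In a chart where the fibers are $z_1\cdots z_k=s'$, the form $\gamma$ is a sum of products of smooth forms with forms $\bigwedge_{i\in I}dz_i/z_i$. For a K\"ahler metric on $\Y$, the squared $L^2$-norm of such a term on a fiber is at most a constant times the logarithmic volume of the fiber in the chart. This volume is $O(|\log|s'||^{k-1})$. We apply Lemma \ref{l-1-1} to $\gamma$ and $\Td_g\wedge\gamma$. This bounds $\GS$ and, after taking the real invariant part, one choice of $r$. Other choices differ by flat sections, which have polylogarithmic growth by \cite{Sc}.

Suppose now that Assumption \ref{a-2-1} holds. For $g\neq1$ the fixed locus is smooth over $\varDelta$ and avoids the nodes, so its contribution is bounded. Let $W$ be the multiplicative class attached to $1+e^{-x/2}$, so that $W_1=W(U)$. The form
$$
\rho'=\ch(\E)-\tfrac12W(T\X)
$$
is smooth on $\X$. By \eqref{e-2-1}, there is a smooth form $\eta$ on $\widetilde\X$ such that, over $\varDelta$,
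$$
\rho_1=\rho'+\ell\wedge\chi+dd^c\eta,\qquad\chi=-\frac12W(T\X)\,\frac{\tanh(\ell/4)}{\ell}.
$$
Outside the central fiber, $\rho_1-\rho'=dd^c(\chi\log\|df\|^2+\eta)$. Hence $\rho'$ is exact on $X_s$, it has the same normal function as $\rho_1$, and
\begin{equation}\label{e-2-4}
\langle\rho_1,\Td(U)\rho_1\rangle=\langle\rho',\Td(U)\rho'\rangle+\int_{X_s}(\chi\log\|df\|^2+\eta)\,\Td(U)\,(\rho_1+\rho').
\end{equation}

The map $H^k(X_0)\to H^k(X_s)$ is injective for $k\neq4$. For $k=4$, its kernel is the cokernel of the evaluation $H^3(X_s)\to\C^{|G|}$ on the vanishing cycles. On invariant parts, this evaluation has a one-dimensional target, and it is nonzero by the assumption on the monodromy. Therefore the invariant form $\rho'$ is exact near $X_0$. By Lemma \ref{l-1-1}, applied with a K\"ahler metric on $\widetilde\X$, the first term on the right of \eqref{e-2-4} is bounded, and so is the resulting single valued lift $r$.

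On a component of $D$ we have, in cohomology, $\rho'=0$ and $\rho_1=-8\tanh(x/4)$, and $\chi$ is the power series $-8\tanh(x/4)/x$. By \eqref{e-2-3}, each of the $|G|$ components contributes to the coefficient of $\log|s|^2$ in \eqref{e-2-4} the coefficient of $x^4$ in
$$
64\tanh^2(x/4)\,\frac{1-e^{-x}}{x}=\Bigl(4x^2-\frac{x^4}6+\cdots\Bigr)\Bigl(1-\frac x2+\frac{x^2}6-\cdots\Bigr).
$$
This coefficient is $1/2$.
\end{proof}

\begin{thm}\label{t-2-4}
The function $\log\tau$ has polylogarithmic growth. Under Assumption \ref{a-2-1},
$$
\log\tau(s)=\tfrac14\log|s|^2+O(\log\log|s|^{-1}).
$$
\end{thm}

\begin{proof}
This follows from Propositions \ref{p-2-2} and \ref{p-2-3}, since $\frac{-56-1+27}{120}+\frac12=\frac14$.
\end{proof}

\section{The Hori--Walcher bundle on the mirror quintic}

\subsection{The mirror quintic}\label{s-3-1}

Put $F=\sum_{i=1}^5x_i^5-w^2\prod_{i=1}^5x_i$, and let $\X\subset\PP^4\times\mathbb{A}^1$ be its zero locus, which is smooth. We write $v=w^2$ and $z^{1/2}=w^{-5}$. The group $\widetilde G=\{\zeta\in\mu_5^5;\ \prod\zeta_i=1\}$ acts by $x_i\mapsto\zeta_ix_i$, and $G=\widetilde G/\mu_5$ has order $125$.

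The fiber $X_w$ is singular exactly when $w^{10}=5^5$. It then has $125$ nodes, which form a free $G$-orbit. For $g\neq1$, the eigenspaces of $g$ have dimension at most three. So $X_w^g$ is independent of $w$, and it consists of plane Fermat curves and sets of five collinear points.

Set $S^\circ=\{w\in\C;\ w\neq0,\ w^{10}\neq5^5\}$. Let $H$ be the local system $H^3(X_w,\C)^G$, with Hodge filtration $\mathcal{F}^\bullet$. Let $\Omega=\Omega_w$ be the Poincar\'e residue of $\sum(-1)^{i-1}x_i\,dx_1\cdots\widehat{dx_i}\cdots dx_5/F$, and put $\widehat\Omega=(5/2\pi i)^3\,v\,\Omega$. We recall some standard facts (\cite{CdGP}, \cite{CK}, \cite{BH}).

\begin{enumerate}
\item The Hodge numbers of $H$ are $(1,1,1,1)$, and $H$ is irreducible over $S^\circ$.
\item We have $\mathcal{L}\widehat\Omega=0$. With $\kappa=-(2\pi i)^{-3}$, the Yukawa coupling is
\begin{equation}\label{e-3-1}
(\widehat\Omega,\vartheta_z^3\widehat\Omega)=\frac{5\kappa}{1-5^5z},\quad\text{equivalently}\quad
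(\Omega,\partial_v^3\Omega)=\frac{8\pi^3i}{25\,(5^5-v^5)}.
\end{equation}
In particular, the $\partial_v^k\Omega$ with $0\leq k\leq3$ form a frame adapted to $\mathcal{F}^\bullet$ for $v^5\neq5^5$.
\item At $v=\infty$ the monodromy is maximally unipotent, and the periods of $\Omega$ are $O(|v|^{-1}\log^3|v|)$. At $v^5=5^5$ the monodromy is a nontrivial transvection, and the periods of $\Omega$ are bounded.
\item The Weil--Petersson metric is the metric induced by the Kodaira--Spencer map with values in $\operatorname{Hom}(H^{3,0},H^{2,1})$. At the points in (3), $\log\|z\,d/dz\|_{\WP}=O(\log\log|s|^{-1})$ for a local coordinate $s$.
\end{enumerate}
The constant in \eqref{e-3-1} matters below. It is given up to sign by the formula of Carlson--Griffiths \cite{CG} at $v=0$. The sign is fixed by the positivity of $i(\widehat\Omega,\overline{\widehat\Omega})$, which is asymptotic to $\frac56i\kappa(\log|z|^{-2})^3$.

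\subsection{The bundle and the tadpole condition}

Let $\Lambda$ be the exterior algebra on $e_1,\dots,e_5$. Let $a_i$ be the exterior product with $e_i$, and let $b_i$ be the dual contraction. Put $A=\C[w]$ and $S=A[x_1,\dots,x_5]$. Following \cite{HW} and \cite{MW}, we define odd operators on $S\otimes\Lambda$ by
$$
Q_i=x_i^2a_i+x_i^3b_i,\quad\theta_i=a_i-x_ib_i,\quad\Gamma=\theta_1\cdots\theta_5,\quad Q=\sum_iQ_i+w\Gamma .
$$
The ten operators $Q_i,\theta_j$ anticommute pairwise, with $Q_i^2=x_i^5$ and $\theta_i^2=-x_i$. Hence
\begin{equation}\label{e-3-2}
Q^2=F,\qquad QQ_i+Q_iQ=2x_i^5 .
\end{equation}
Give $e_i$ the degree $1/2$ and the character $\zeta\mapsto\zeta_i^3$. Then $Q$ is $\widetilde G$-invariant of degree $5/2$. Let $P^0=S\otimes\Lambda^{\mathrm{ev}}$, and let $P^1$ be $S\otimes\Lambda^{\mathrm{odd}}$ with degrees raised by $5/2$. The graded module $M=\operatorname{coker}(Q:P^1\to P^0)$ defines a $G$-equivariant sheaf $\E$ on $\X$. On $\PP^4\times\mathbb{A}^1$ it has the resolution
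\begin{equation}\label{e-3-3}
0\to\OO(-3)^{5}\oplus\OO(-4)^{10}\oplus\OO(-5)\to\OO\oplus\OO(-1)^{10}\oplus\OO(-2)^5\to\E\to0 .
\end{equation}
By \eqref{e-3-2}, the periodic complex defined by $Q$ on $\X$ is split exact wherever some $x_i\neq0$. So $\E$ is a vector bundle on all of $\X$. We write $E_w=\E|_{X_w}$.

Let $B(\alpha,\beta)$ be the coefficient of $e_1\wedge\dots\wedge e_5$ in $\alpha^t\wedge\beta$, where $t$ reverses products. The form $B$ is symmetric and nondegenerate, and $a_i$ and $b_i$ are self-adjoint for it. Since $\theta_5\cdots\theta_1=\Gamma$, the operator $Q$ is also self-adjoint. Since $\ker Q=\operatorname{im}Q$ on $\X$, the form $B(Qp,p')$ on $P^0$ induces an invariant nondegenerate symmetric form on $\E$. Thus $\End\E=\Sym^2\E\oplus\wedge^2\E$.

The following statement has its physical origin in the orientifolds of \cite{BHHW}.

\begin{prop}\label{p-3-1}
If $X_w$ is smooth, then $E_w$ satisfies the tadpole condition.
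\end{prop}

\begin{proof}
Let $j:X_w\to\PP^4$ be the inclusion, and let $\psi^2=\Sym^2-\wedge^2$ be the Adams operation. In $K_G(\PP^4)$, let $t_i$ and $\xi$ be the classes of the ideal sheaves $(x_i)$ and $(F)$. The summand of \eqref{e-3-3} generated by $e_I$ has square $t_I=\prod_{i\in I}t_i$ if $|I|$ is even, and $\xi t_I$ if $|I|$ is odd. The Koszul relation $\prod(1-t_i)=0$ shows that the sums of the $t_I$ over even and over odd subsets are equal. Therefore
$$
2\,j_*\bigl((1+\xi)\psi^2E_w\bigr)=2\,\psi^2(j_*E_w)=(1-\xi)\prod_i(1+t_i)=j_*j^*\prod_i(1+t_i),
$$
where the first equality is Adams--Riemann--Roch for a divisor. On $X_w$ we have $\sum t_i=\Omega^1_{X_w}+\xi+1$, so that $j^*\prod(1+t_i)=2(1+\xi)\Theta$.

Let $\PP(V)$ be a component of $(\PP^4)^g$. Then $g$ acts trivially on $\xi|_{\PP(V)}$. By Riemann--Roch, the class $\ch_g(\psi^2E_w-\Theta)$ on $X_w\cap\PP(V)$, multiplied by an invertible polynomial in the hyperplane class, has zero direct image in $\PP(V)$. This class is even, and it is $G$-invariant because $G$ is abelian. If it is not empty, $X_w\cap\PP(V)$ is $X_w$, a plane curve, or five points permuted transitively by $G$. In each case the direct image is injective on invariant even classes.
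\end{proof}

\subsection{The cohomology of $\wedge^2\E$}

\begin{prop}\label{p-3-2}
We have $H^j(\X,\wedge^2\E)^G=0$ for $j\neq2$, and $H^2(\X,\wedge^2\E)^G\cong A/(w)$. In particular, $(X_w,G,E_w)$ is admissible for $w\in S^\circ$, Assumption \ref{a-2-1} holds at $w^{10}=5^5$, and
\begin{equation}\label{e-3-4}
\log\tau(X_w,G,E_w)=4\log|w|+O(1)\qquad(w\to0).
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1.} Let $\fE^j$ be the space of $\widetilde G$-invariant endomorphisms of $S\otimes\Lambda$ of degree $5j/2$. The supercommutator with $Q$ is a differential $\delta=\delta_0+w\delta_1$ on $\fE$. Put $R=S/(F)$. By \cite{Ei} and \cite{Bu}, $H^j(\fE)$ is the invariant part of degree zero of $\operatorname{Ext}^j_R(M,M)$ for $j>0$. For $j=0$, it is that of $\End_R(M)$ modulo the maps factoring through a free module.

By \eqref{e-3-3}, $H^0(\E(k))=M_k$ and $H^1(\E(k))=H^2(\E(k))=0$ for all $k$. Applying $\mathcal{H}om(\cdot,\E)$ to a free resolution of $M$, we get $\operatorname{Ext}^j_R(M,M)_0=H^j(\X,\End\E)$ for $j\leq2$. These statements and the next step also hold on each fiber, with $w$ replaced by a number.

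\textbf{Step 2.} In one variable, put $\varepsilon=ab-ba$. The endomorphisms of $\C[x]\otimes\Lambda(e)$ have the basis $b$, $\theta^n$, $\theta^n\varepsilon$ $(n\geq0)$ over $\C$, and
$$
\delta_0\theta=0,\qquad\delta_0b=\theta^4,\qquad\delta_0\varepsilon=-2\theta^5,\qquad\varepsilon\theta=-\theta\varepsilon .
$$
So the $\delta_0$-cohomology is $\C[\theta]/(\theta^4)$. If we omit the basis element $b$, it becomes $\C[\theta]/(\theta^5)$.

Let $\fE'\subset\fE$ be the $A$-span of the invariant monomials $m=\prod\theta_i^{n_i}\varepsilon_i^{k_i}$ with $k_i\in\{0,1\}$. Such a monomial is invariant exactly when the $n_i$ are congruent modulo $5$. By the K\"unneth formula, $H(\fE',\delta_0)$ has the basis $1,\Gamma,\dots,\Gamma^4$, and $H(\fE,\delta_0)$ has the basis $1,\Gamma,\Gamma^2,\Gamma^3$. Hence $H(\fE/\fE',\delta_0)$ is concentrated in degree $3$. The operator $\delta_1$ raises the degree in each variable by $1/2$, so it maps $\fE$ into $\fE'$. Therefore $\delta=\delta_0$ on $\fE/\fE'$, and $H^j(\fE',\delta)=H^j(\fE,\delta)$ for $j\leq2$.

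Write $\fE'=\fE'_+\oplus\fE'_-$ according to the parity of $\sum(n_i+k_i)$. Both summands are stable under $\delta_0$. Since $\Gamma$ commutes with $\theta_i$ and anticommutes with $\varepsilon_i$, we have
$$
\delta_1m=\bigl(1-(-1)^{\sum(n_i+k_i)}\bigr)\Gamma m .
$$
So $\fE'_+$ is a subcomplex, and $\delta=\delta_0$ on $\fE'_+$ and on $\fE'/\fE'_+$. By the five lemma, the subcomplex
$$
A\xrightarrow{0}A\Gamma\xrightarrow{2w}A\Gamma^2\xrightarrow{0}A\Gamma^3\xrightarrow{2w}A\Gamma^4
$$
is quasi-isomorphic to $(\fE',\delta)$. Thus $H^0(\fE)=A$, $H^1(\fE)=0$ and $H^2(\fE)=A/(w)$. On the fiber $w=0$, the spaces $H^j(\End E_0)^G$ for $j=1,2$ are the lines spanned by $\Gamma^j$.

\textbf{Step 3.} On each fiber, $E_w$ is self-dual, $E_w(k)$ has no sections for $k<0$, and $H^0(E_w)$ is spanned by one section $\sigma$. So an endomorphism factoring through a free module is a multiple of $\sigma\otimes\sigma$. By Step 2, every invariant endomorphism is a combination of $\sigma\otimes\sigma$ and the identity, and these are symmetric. Hence $H^0(\wedge^2E_w)^G=0$, and $H^3(\wedge^2E_w)^G=0$ by Serre duality. The same then holds on $\X$.

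Modulo $w^2$, the bundle $\E$ is a deformation of the orthogonal bundle $E_0$ on the constant variety $X_0$. Its Kodaira--Spencer class $\pm\Gamma$ therefore lies in $H^1(\wedge^2E_0)^G$. It follows that $H^1(\Sym^2E_0)^G=0$, and so $H^2(\Sym^2E_0)^G=0$ by duality. Hence the module $A/(w)$ belongs to the summand $\wedge^2\E$. This proves the first assertion.

The canonical section of $\lambda^G(\wedge^2\E)$ thus has a simple zero at $w=0$. Since the Quillen metric is smooth, $\log\tau^G(\wedge^2E_w)=\log|w|^2+O(1)$. The other factors of $\tau$ are smooth and positive at $w=0$, which gives \eqref{e-3-4}.
\end{proof}

By \eqref{e-3-3}, $\E$ defines an embedding of $\X$ in a Grassmann bundle over $\PP^4\times\PP^1$. An equivariant resolution of the closure is a smooth projective model to which $\E$ extends. So Section 2 applies at every point of $\PP^1$.

\subsection{The normal function}

For $g\neq1$, only the $(1,1)$-part of $\rho_g$ on a fixed curve $Z$ contributes to $r_g$. It is a combination of first Chern forms of algebraic bundles on $Z\times\mathbb{A}^1$. Every line bundle on $Z\times\mathbb{A}^1$ comes from $Z$, so $dr_g=0$. Hence
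\begin{equation}\label{e-3-5}
\omega_E=d(r,dr).
\end{equation}
The normal function of the matrix factorization was computed by Morrison--Walcher \cite{MW} by means of a pair of conics. We need its exact normalization and its real lift, so we give a direct computation. Put $c=-1875/(16\pi^2)$.

\begin{lem}\label{l-3-3}
The forms $dr$ and $\pm c\,w^{-4}\Omega\,dw$ have the same class in $H^1(S^\circ,H)$.
\end{lem}

\begin{proof}
The class of $dr$ is, up to sign, the Leray component of the $(2,2)$-part of $\rho_1$. Let $\mathscr{V}$ be the part of $\X|_{S^\circ}$ where $\prod x_i\neq0$, with fibers $V_w$.

We first show that $H$ is a direct summand of the local system $H^3(V_w)^G$, so that it suffices to compute on $\mathscr{V}$. In the coordinates $y_i=x_i^5/\prod_jx_j$, the quotient $V_w/G$ is the hypersurface $\sum y_i=v$ in the four-dimensional torus $\mathbb{T}=\{\prod y_i=1\}$. Its Euler characteristic is $-5$, and the restriction from $\mathbb{T}$ is bijective in degrees less than $3$ and injective in degree $3$ (see \cite{DK}). So its third Betti number is $8$. The map $H\to H^3(V_w)^G$ is nonzero on $\Omega$, so it is injective by irreducibility. Its image has weight $3$, while $H^3(\mathbb{T})$ has rank $4$ and weight $6$. Thus $H^3(V_w)^G=H\oplus H^3(\mathbb{T})$.

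The class of $W_1$ is a polynomial in the hyperplane class, which vanishes on $\mathscr{V}$. It remains to compute $\ch_2(\E)$, and we may do so on the finite \'etale cover $x_i=\xi_i^2$. Put
$$
u_i=\frac{\xi_i^5}{w\,\xi_1\cdots\xi_5},\qquad\text{so that}\quad\sum u_i^2=1,\quad\prod u_i=w^{-5}.
$$
In the generators $e_i/\xi_i$ of $\Lambda$, we have $Q=w\,\xi_1\cdots\xi_5\,(\sum u_i\gamma_i+\Gamma')$ with the constant matrices $\gamma_i=a_i+b_i$ and $\Gamma'=\prod(a_i-b_i)$. Here $\Gamma'^2=-1$, and $\Gamma'$ anticommutes with each $\gamma_i$. The operators $\sigma_i=\gamma_i\Gamma'^{-1}$ on $\Lambda^{\mathrm{ev}}=\C^{16}$ therefore anticommute and have square $1$. Their product is $\pm\prod(a_i+b_i)(a_i-b_i)=\pm\prod\varepsilon_i$, which is the scalar $\pm1$ on $\Lambda^{\mathrm{ev}}$.

So $\E$ is the cokernel of $1+\sum u_i\sigma_i$, and it is isomorphic to the image of the idempotent $p=\frac12(1-\sum u_i\sigma_i)$. By Chern--Weil theory, $\ch_2(\E)$ is represented by
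$$
-\frac1{8\pi^2}\operatorname{tr}\bigl(p\,(dp)^4\bigr)=\pm\frac1{8\pi^2}\cdot\frac{24\cdot16}{32}\,\varpi=\pm\frac3{2\pi^2}\varpi,
$$
where $\varpi=\sum(-1)^{i-1}u_i\,du_1\cdots\widehat{du_i}\cdots du_5$. Finally,
$$
\varpi=\pm\prod_iu_i\bigwedge_{i\leq4}d\log\frac{u_i}{u_5}
=\pm\Bigl(\frac52\Bigr)^4w^{-5}\bigwedge_{i\leq4}d\log\frac{x_i}{x_5}
=\pm\Bigl(\frac52\Bigr)^4w^{-5}\,dv\wedge\Omega .
$$
The last equality comes from $dF=0$ on $\X$. Since $dv=2w\,dw$, we obtain $\pm c\,w^{-4}dw\wedge\Omega$.
\end{proof}

Since \eqref{e-3-5} is even in $r$, we replace $r$ by $-r$ if necessary and assume that the sign in Lemma \ref{l-3-3} is $+$. We define a multivalued holomorphic section of $H\otimes\OO_{S^\circ}$ by
$$
\tilde\nu(w)=c\int_\infty^wu^{-4}\,\Omega_u\,du .
$$
Near $\infty$ we integrate along rays. Then $\tilde\nu$ is single valued there, and odd in $w$.

By \eqref{e-3-1}, near $u=w=0$ the function $(\Omega_u,\Omega_w)$ is a power series in $u^2$ and $w^2$ with lowest term $\frac16Y_0(w^2-u^2)^3$, where $Y_0=8\pi^3i/5^7$. Integrating term by term, we find on every branch near $w=0$
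\begin{equation}\label{e-3-6}
(\tilde\nu,\Omega)=(\text{an even holomorphic function})+\tfrac89\,c\,Y_0\,w^3+O(w^5).
\end{equation}

\begin{prop}\label{p-3-4}
The real lift $r$ can be chosen so that $\tilde\nu-r$ is a single valued section of $\mathcal{F}^2$ over $S^\circ$.
\end{prop}

\begin{proof}
By Lemma \ref{l-3-3}, there is a multivalued flat section $m$ such that $\sigma=\tilde\nu-r-m$ is single valued. Then $\im\sigma$ is a single valued primitive of $\im d\tilde\nu$. It is the only one, because $H$ has no nonzero global flat section. The family is pulled back from the $v$-line, and $d\tilde\nu$ is odd in $w$, so $\im\sigma$ is odd. Near $\infty$, the flat section $\im m=\im\tilde\nu-\im\sigma$ is therefore odd. The monodromy around $v=\infty$ has no eigenvalue $-1$, so $\im m=0$. We absorb $m$ in $r$.

By Lemma \ref{l-1-2}, the function $(\tilde\nu-r,\Omega)$ is holomorphic on $S^\circ$. It is bounded at $0$ by \eqref{e-3-6}. By Proposition \ref{p-2-3} and fact (3) of Section \ref{s-3-1}, it has polylogarithmic growth at $w^{10}=5^5$, and it tends to zero at $\infty$. So it vanishes. Since $\partial(\tilde\nu-r)$ takes values in $\mathcal{F}^1$, differentiation gives $(\tilde\nu-r,\partial_v\Omega)=0$. Thus $\tilde\nu-r\in(\mathcal{F}^2)^\perp=\mathcal{F}^2$.
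\end{proof}

\section{Comparison with the real genus one potential}

\subsection{A potential for $\omega_E$}

A \emph{holomorphic lift} is a local holomorphic section $\nu$ of $H\otimes\OO$ with $\nu-r\in\mathcal{F}^2$. By Lemma \ref{l-1-2}, holomorphic lifts exist near every smooth fiber.

\begin{lem}\label{l-4-1}
For any holomorphic lift $\nu$, we have $\omega_E=4\pi\,dd^c\im(\nu,r)$.
\end{lem}

\begin{proof}
Put $\phi=(\nu,r)$. Since $\bar\partial r$ takes values in the isotropic bundle $\mathcal{F}^2$, we have $\bar\partial\phi=(r,\bar\partial r)$. By conjugation, $\partial\bar\phi=(r,\partial r)$. Hence $d(r,dr)=\partial\bar\partial(\phi-\bar\phi)=4\pi\,dd^c\im\phi$.
\end{proof}

We define a multivalued function on $S^\circ$ by
$$
h=\im\Bigl[(\tilde\nu,r)+\int_\infty^w(\tilde\nu,d\tilde\nu)\Bigr].
$$
If we add the same real flat section to $\tilde\nu$ and $r$, then $dh$ does not change. By Proposition \ref{p-3-4} the monodromy acts in this way, so $dh$ is single valued.

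Let $\nu$ be a holomorphic lift, and put $\eta=\tilde\nu-\nu\in\mathcal{F}^2$. Then $(\eta,r)=(\eta,\nu)$ and $(\eta,d\tilde\nu)=0$. Expanding $\tilde\nu=\nu+\eta$, we obtain
\begin{equation}\label{e-4-1}
d\bigl(h-\im(\nu,r)\bigr)=\im\Xi,\qquad
\Xi=d(\eta,\nu)+(\tilde\nu,d\tilde\nu)=(\nu,d\nu)-(\eta,d\eta).
\end{equation}

\subsection{A formula for the invariant}

\begin{thm}\label{t-4-2}
The function $h$ is single valued, and there is a constant $C>0$ such that, on $S^\circ$,
$$
\tau(X_w,G,E_w)=C\,|1-5^5z|^{1/2}\,\Bigl\|z\frac d{dz}\Bigr\|^2_{\WP}\,e^{4\pi h}.
$$
\end{thm}

\begin{proof}
By Theorem \ref{t-1-5} and Lemma \ref{l-4-1}, the function
$$
\varphi=\log\tau-\log\|\partial_v\|^2_{\WP}-4\pi h
$$
is harmonic on $S^\circ$, with single valued differential. We examine it at each puncture.

Let $w_0^{10}=5^5$ and $s=w-w_0$. By Proposition \ref{p-2-3}, after adding a real flat section to $r$ and $\tilde\nu$, both are single valued near $w_0$ and $r$ has bounded norm. Then $(\tilde\nu,d\tilde\nu)=c\,w^{-4}(r,\Omega)\,dw$ is single valued and holomorphic with polylogarithmic growth, so it extends over $w_0$. The coordinates of $\tilde\nu$ in a flat frame are bounded, and flat sections have norm $O(|\log|s||^{1/2})$ by \cite{Sc}. Hence $h$ is single valued near $w_0$, and $h=O(|\log|s||^{1/2})$. By Theorem \ref{t-2-4},
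$$
\varphi=\tfrac12\log|w-w_0|+o(\log|w-w_0|).
$$

At $w=0$, take a holomorphic lift $\nu$ that is regular at $0$. Then $\eta=g_0\Omega+g_1\partial_v\Omega$ is meromorphic. Since $d\tilde\nu$ takes values in $\mathcal{F}^3$, we have $g_1\partial_v^2\Omega\,dv\equiv-d\nu$ modulo $\mathcal{F}^2$. So $g_1$ has at most a simple pole in $w$. The same is then true of $(\eta,d\eta)=g_1^2(\partial_v\Omega,\partial_v^2\Omega)\,dv$, and hence of $\Xi$. By \eqref{e-4-1} and \eqref{e-3-6},
$$
\operatorname*{Res}_{w=0}\Xi=\operatorname*{Res}_{w=0}\,c\,w^{-4}(\tilde\nu,\Omega)\,dw=\frac89c^2Y_0=\frac{5i}{4\pi}.
$$
Hence $h$ is single valued near $0$, and $4\pi h=5\log|w|+O(1)$. By \eqref{e-3-4},
$$
\varphi=-\log|w|+O(1).
$$

It follows that $\varphi+\log|w|-\frac12\log|w^{10}-5^5|$ extends to a single valued harmonic function on $\C$. By Theorem \ref{t-2-4} and Proposition \ref{p-2-3}, it has polylogarithmic growth at $\infty$, so it is constant. Since $\|\partial_v\|_{\WP}^2=25|w|^{-4}\|z\,d/dz\|_{\WP}^2$, the powers of $|w|$ cancel, and we obtain the formula.
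\end{proof}

\subsection{The large complex structure limit}

Near $z=0$, the equation $\mathcal{L}\widehat\Omega=0$ takes the form $\vartheta_q^2Y^{-1}\vartheta_q^2(\widehat\Omega/I_0)=0$ (see \cite{CK}). So there is a frame with
\begin{equation}\label{e-4-2}
\eta_3=\widehat\Omega/I_0,\quad\vartheta_q\eta_3=\eta_2,\quad\vartheta_q\eta_2=Y\eta_1,\quad\vartheta_q\eta_1=\eta_0,\quad\vartheta_q\eta_0=0 .
\end{equation}
The sections $\eta_3,\eta_2$ span $\mathcal{F}^2$, and $\eta_0,\dots,\eta_j$ span the step of weight $2j$ of the monodromy weight filtration. By \eqref{e-3-1}, we have $(\eta_3,\eta_0)=\kappa$, $(\eta_2,\eta_1)=-\kappa$, and $(\eta_j,\eta_k)=0$ for $j+k\neq3$. The \emph{canonical holomorphic lift} $\nu$ is the component of $\tilde\nu$ in the span of $\eta_0$ and $\eta_1$.

\begin{thm}\label{t-4-3}
We have
\begin{equation}\label{e-4-3}
\nu=2\pi i\,\bigl(\mathcal{T}\eta_0-(\vartheta_q\mathcal{T})\,\eta_1\bigr).
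\end{equation}
There is a constant $C>0$ such that, near $z=0$,
$$
\tau(X_w,G,E_w)=C\,\bigl|\exp(-\mathcal{A}-\mathcal{K})\bigr|^4\,\Bigl\|q\frac d{dq}\Bigr\|^2_{\WP}\,e^{4\pi\im(\nu,r)}.
$$
\end{thm}

\begin{proof}
Write $\nu=a\eta_0+b\eta_1$ and $\eta=\tilde\nu-\nu=g_0\eta_3+g_1\eta_2$. Since $\vartheta_q\tilde\nu$ is a multiple of $\eta_3$, we deduce from \eqref{e-4-2} that $b=-\vartheta_qa$ and $g_1Y=\vartheta_q^2a$.

The definition of $\tilde\nu$ reads $\vartheta_z\tilde\nu=\frac38(2\pi i)z^{1/2}\widehat\Omega$. Since $(\widehat\Omega,\vartheta_z^k\widehat\Omega)=0$ for $k\leq2$, we get from \eqref{e-3-1}
$$
\mathcal{L}(\tilde\nu,\widehat\Omega)=(1-5^5z)(\vartheta_z\tilde\nu,\vartheta_z^3\widehat\Omega)=\tfrac{15}8\,(2\pi i)\,\kappa\,z^{1/2},
$$
where we now choose the branch $z^{1/2}=-w^{-5}$, in $\mathcal{T}$ as well as in these two formulas. The other branch only changes the sign in \eqref{e-4-3}. The recursion for the coefficients gives $\mathcal{L}(I_0\mathcal{T})=\frac{15}8z^{1/2}$. A solution of $\mathcal{L}$ that tends to zero at $z=0$ is zero, so $(\tilde\nu,\widehat\Omega)=2\pi i\,\kappa I_0\mathcal{T}$ on this branch. Since $(\tilde\nu,\widehat\Omega)=-\kappa I_0a$, we obtain $a=2\pi i\,\mathcal{T}$ on the branch $z^{1/2}=w^{-5}$ fixed in Section \ref{s-3-1}. This proves \eqref{e-4-3}.

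In \eqref{e-4-1} we now have $(\nu,d\nu)=0$ and $(\eta,\vartheta_q\eta)=-\kappa g_1^2Y$. By \eqref{e-0-1},
$$
\Xi=\kappa\,(2\pi i)^2\,\frac{(\vartheta_q^2\mathcal{T})^2}{Y}\,\frac{dq}q=-\frac i\pi\,d\mathcal{A}.
$$
Hence $4\pi h=4\pi\im(\nu,r)-4\operatorname{Re}\mathcal{A}$ up to a constant. Moreover, $z\,d/dz=I_1\,q\,d/dq$, and $|1-5^5z|^{1/2}|I_1|^2=|e^{-\mathcal{K}}|^4$ by \eqref{e-0-1}. We substitute these into Theorem \ref{t-4-2}.
\end{proof}

Finally, we show that $\tau$ determines the enumerative series by the procedure of \cite{BCOV}.

\begin{cor}\label{c-4-4}
Put $t=\log q$. For $\operatorname{Re}t$ and $\operatorname{Re}t'$ sufficiently negative, $\partial_t\log\tau$ is the restriction to $t'=\bar t$ of a holomorphic function of $(t,t')$, and
$$
\lim_{t'\to-\infty}\Bigl(-\frac12\,\partial_t\log\tau\Bigr)=\partial_t(\mathcal{A}+\mathcal{K}).
$$
\end{cor}

\begin{proof}
Regard conjugate sections as holomorphic functions of $t'$, and put $T=t+t'$. The pairing $P_{jk}=(\eta_j,\bar\eta_k)$ is a polynomial in $T$ of degree at most $j+k-3$, with coefficients holomorphic in $(e^t,e^{t'})$. The coefficient of $T^{j+k-3}$ is constant, because $\eta_j$ is flat modulo lower weights. Since $P_{33}\sim-\frac56\kappa T^3$, the determinant $\Delta=P_{33}P_{22}-P_{23}P_{32}$ has degree exactly $4$. Now $\|q\,d/dq\|_{\WP}^2$ is a constant multiple of $\Delta/P_{33}^2$, so its logarithmic derivative in $t$ is $O(1/T)$.

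The section $\sigma=\nu-r=\sigma_3\eta_3+\sigma_2\eta_2$ is determined by $(\sigma,\bar\eta_k)=(\nu-\bar\nu,\bar\eta_k)$ for $k=2,3$. As $t'\to-\infty$, the right side is $O(T^{k-2})$, so $\sigma_2$ and $\sigma_3$ are $O(1/T)$ by Cramer's rule. The coefficients of $\bar\sigma$ grow at most polynomially in $T$, and those of $\bar\nu$ are $O(e^{t'/2})$. Therefore $2i\im(\nu,r)=(\bar\nu,\bar\sigma)-(\nu,\sigma)$ tends to zero, locally uniformly in $t$. The result follows from Theorem \ref{t-4-3}.
\end{proof}

\begin{thebibliography}{BHHW}

\bibitem[A]{A} A. Ashmore, J. J. Murgas Ibarra, D. D. McNutt, C. Strickland-Constable, E. E. Svanes, D. Tennyson and S. Winje, \emph{A heterotic Kodaira--Spencer theory at one-loop}, arXiv:2306.10106.

\bibitem[BCOV]{BCOV} M. Bershadsky, S. Cecotti, H. Ooguri and C. Vafa, \emph{Kodaira--Spencer theory of gravity and exact results for quantum string amplitudes}, Comm. Math. Phys. 165 (1994).

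\bibitem[BH]{BH} F. Beukers and G. Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989).

\bibitem[Bi]{Bi} J.-M. Bismut, \emph{Equivariant immersions and Quillen metrics}, J. Differential Geom. 41 (1995).

\bibitem[BGS]{BGS} J.-M. Bismut, H. Gillet and C. Soul\'e, \emph{Analytic torsion and holomorphic determinant bundles I--III}, Comm. Math. Phys. 115 (1988).

\bibitem[BHHW]{BHHW} I. Brunner, K. Hori, K. Hosomichi and J. Walcher, \emph{Orientifolds of Gepner models}, JHEP 02 (2007), 001.

\bibitem[Bu]{Bu} R.-O. Buchweitz, \emph{Maximal Cohen--Macaulay modules and Tate cohomology}, Amer. Math. Soc., 2021.

\bibitem[CdGP]{CdGP} P. Candelas, X. de la Ossa, P. Green and L. Parkes, \emph{A pair of Calabi--Yau manifolds as an exactly soluble superconformal theory}, Nuclear Phys. B 359 (1991).

\bibitem[CG]{CG} J. Carlson and P. Griffiths, \emph{Infinitesimal variations of Hodge structure and the global Torelli problem}, Journ\'ees de g\'eom\'etrie alg\'ebrique d'Angers, Sijthoff and Noordhoff, 1980.

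\bibitem[Cl]{Cl} C. H. Clemens, \emph{Degeneration of K\"ahler manifolds}, Duke Math. J. 44 (1977).

\bibitem[CL]{CL} K. Costello and S. Li, \emph{Anomaly cancellation in the topological string}, arXiv:1905.09269.

\bibitem[CK]{CK} D. Cox and S. Katz, \emph{Mirror symmetry and algebraic geometry}, Amer. Math. Soc., 1999.

\bibitem[DK]{DK} V. Danilov and A. Khovanskii, \emph{Newton polyhedra and an algorithm for computing Hodge--Deligne numbers}, Math. USSR-Izv. 29 (1987).

\bibitem[Ei]{Ei} D. Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. 260 (1980).

\bibitem[EFM1]{EFM1} D. Eriksson, G. Freixas i Montplet and C. Mourougane, \emph{BCOV invariants of Calabi--Yau manifolds and degenerations of Hodge structures}, Duke Math. J. 170 (2021).

\bibitem[EFM2]{EFM2} D. Eriksson, G. Freixas i Montplet and C. Mourougane, \emph{On genus one mirror symmetry in higher dimensions and the BCOV conjectures}, Forum Math. Pi 10 (2022).

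\bibitem[FLY]{FLY} H. Fang, Z. Lu and K.-I. Yoshikawa, \emph{Analytic torsion for Calabi--Yau threefolds}, J. Differential Geom. 80 (2008).

\bibitem[GZ]{GZ} P. Georgieva and A. Zinger, \emph{Real Gromov--Witten theory in all genera and real enumerative geometry: construction}, Ann. of Math. 188 (2018).

\bibitem[Ha]{Ha} R. Hain, \emph{Biextensions and heights associated to curves of odd genus}, Duke Math. J. 61 (1990).

\bibitem[HW]{HW} K. Hori and J. Walcher, \emph{F-term equations near Gepner points}, JHEP 01 (2005), 008.

\bibitem[I1]{I1} D. Imaike, \emph{Analytic torsion for irreducible holomorphic symplectic fourfolds with involution, I: Construction of an invariant}, arXiv:2406.18023.

\bibitem[I2]{I2} D. Imaike, \emph{Analytic torsion for irreducible holomorphic symplectic fourfolds with involution, II: the singularity of the invariant}, with an appendix by K.-I. Yoshikawa, arXiv:2411.13911.

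\bibitem[Ma]{Ma} X. Ma, \emph{Submersions and equivariant Quillen metrics}, Ann. Inst. Fourier 50 (2000).

\bibitem[MW]{MW} D. Morrison and J. Walcher, \emph{D-branes and normal functions}, Adv. Theor. Math. Phys. 13 (2009).

\bibitem[PSW]{PSW} R. Pandharipande, J. Solomon and J. Walcher, \emph{Disk enumeration on the quintic 3-fold}, J. Amer. Math. Soc. 21 (2008).

\bibitem[PZ]{PZ} A. Popa and A. Zinger, \emph{Mirror symmetry for closed, open, and unoriented Gromov--Witten invariants}, Adv. Math. 259 (2014); arXiv:1010.1946.

\bibitem[Sc]{Sc} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

\bibitem[St]{St} J. Steenbrink, \emph{Limits of Hodge structures}, Invent. Math. 31 (1976).

\bibitem[W1]{W1} J. Walcher, \emph{Extended holomorphic anomaly and loop amplitudes in open topological string}, arXiv:0705.4098.

\bibitem[W2]{W2} J. Walcher, \emph{Evidence for tadpole cancellation in the topological string}, arXiv:0712.2775.

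\bibitem[Y1]{Y1} K.-I. Yoshikawa, \emph{K3 surfaces with involution, equivariant analytic torsion, and automorphic forms on the moduli space}, Invent. Math. 156 (2004).

\bibitem[Y2]{Y2} K.-I. Yoshikawa, \emph{On the singularity of Quillen metrics}, Math. Ann. 337 (2007).

\bibitem[Y3]{Y3} K.-I. Yoshikawa, \emph{On the behavior of analytic torsion for twisted canonical bundles under degenerations}, arXiv:2602.14797.

\end{thebibliography}

\end{document}
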